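# No percolation at criticality in Poisson random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Faggionato and Mimun described the connection probabilities of three Poisson random graphs with bounded edges at every intensity except the critical one. We settle the critical case in every dimension $d\ge2$: there is no infinite cluster, and the percolation probability is continuous in the intensity. We need neither their regularity assumption nor bounded edges. The result covers the Miller–Abrahams graph with any energy law, the Boolean model with any radius law of finite $d$-th moment, the random connection model with any integrable radial connection function, and a large family of weight-dependent random connection models.

## 1. Introduction

### The models

Let $d\ge2$, let $(M,\nu)$ be a standard probability space of marks, and put $X=\mathbb R^d\times M$ and $m=\mathrm{Leb}\otimes\nu$. The mark of $x\in X$ is $a_x$. In geometric expressions, $x$ stands for its position. Let $g:[0,\infty)\times M^2\to[0,1]$ be measurable and symmetric in the marks, and set
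$$\varphi(x,y)=g(|x-y|,a_x,a_y).$$

The vertices of $G=G_\lambda$ form a Poisson process of intensity $\lambda m$. Each pair $x,y$ is joined independently with probability $\varphi(x,y)$. For finite $S\subset X$, the graph $G^S$ is obtained by adding the points of $S$, with edges drawn by the same rule. Let $o$ be a point at the origin with a mark of law $\nu$, and let $C_o$ be its cluster. Put
$$\theta(\lambda)=\mathbb P(|C_o|=\infty\text{ in }G_\lambda^o),\qquad \lambda_c=\inf\{\lambda:\theta(\lambda)>0\}.$$

We consider three classes.

**(A) Marks with a range.** There is a measurable $R:M\to[1,\infty)$ with $\int R^d\,d\nu<\infty$ such that $g(r,a,b)=0$ for $r>R(a)+R(b)$.

This includes every model with bounded edges, such as the Miller–Abrahams graph $g=\mathbf 1\{r+|a|+|b|+|a-b|\le\zeta\}$. It also includes the Boolean model $g=\mathbf 1\{r\le a+b\}$ when the radius has finite $d$-th moment.

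**(B) No marks.** Here $M$ is a single point and $0<\int_{\mathbb R^d}g(|z|)\,dz<\infty$. We write $\bar g(u)=\int_{|z|>u}g(|z|)\,dz$.

**(C) Weight-dependent models.** Here $\nu$ is uniform on $(0,1]$ and, up to constant factors,
$$g(r,s,t)\asymp\min\{1,(\kappa(s,t)r^d)^{-\alpha}\},\qquad\alpha>1.$$
The kernel $\kappa>0$ is symmetric, $t\mapsto\kappa(s,t)$ is nondecreasing, and $t\mapsto t^{-\beta}\kappa(s,t)$ is nonincreasing for some $\beta<1$.

For $0<\gamma<1$, examples are continuum scale-free percolation, $\kappa=(st)^\gamma$; the soft Boolean model, $\kappa=(s\wedge t)^\gamma$; and the age-dependent model, $\kappa=(s\wedge t)^\gamma(s\vee t)^{1-\gamma}$. See [GHMM].

### Previous results

**Away from $\lambda_c$.** Let $S_n=\partial[-n,n]^d$. Faggionato and Mimun [FM] treat the random connection, Miller–Abrahams and Boolean models with bounded edges, under a piecewise continuity assumption. They prove that $\mathbb P_\lambda(o\leftrightarrow S_n)\le e^{-cn}$ for $\lambda<\lambda_c$, and that $\theta(\lambda)\ge c\min\{\lambda-\lambda_c,1\}$ for $\lambda>\lambda_c$.

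Sharpness has since been proved for general unmarked models [Hi], and for marked models under a uniform moment bound [CD, CL1]. For Boolean models it is known under a moment of order $5d-3$ [DRT], and for all but countably many power laws [DT]. Slab or truncation theorems for $\lambda>\lambda_c$ appear in [Pen, DT]. None of these results decides what happens at $\lambda_c$.

**At $\lambda_c$, in the continuum.** The identity $\theta(\lambda_c)=0$ is known for planar Boolean models [ATT]. It is also known for high-dimensional or sufficiently spread-out models [HHLM, DH, CD], and in the weak decay regime, where long edges are abundant [Mö]. To my knowledge it was open in $d=3$ for all the models of [FM], including the Gilbert graph $g=\mathbf 1\{r\le1\}$.

**At criticality, on the lattice.** Kozma and Nitzan [KN] reduced $\theta(p_c)=0$ on $\mathbb Z^d$ to a gluing inequality. That inequality was proved in 2026 [Le, OA]; see [BR, Go2, Jo] for expositions. Pei [Pei] extended the conclusion to long-range kernels with $\liminf_n n^d\sum_{|x|>n}J(x)=0$. Together with Berger's theorem [Be], this covers all summable power laws except $J(x)\asymp|x|^{-2d}$.

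### New results

**Theorem 1.** *Let $d\ge2$ and assume (A), (B) or (C). Then $\theta$ is continuous on $[0,\infty)$. In particular, $\theta(\lambda_c)=0$ whenever $\lambda_c<\infty$.*

For the Boolean and unmarked models, the integrability assumptions are optimal: without them, $\theta(\lambda)=1$ for all $\lambda>0$. Class (B) includes the decay $r^{-2d}$ and arbitrarily irregular tails. Class (A) requires no monotonicity or irreducibility in the marks.

**Corollary.** *For the models of [FM], the two estimates above are completed by*
$$\lim_{n\to\infty}\mathbb P_{\lambda_c}(o\leftrightarrow S_n)=0,\qquad \lim_{\lambda\downarrow\lambda_c}\theta(\lambda)=0 .$$
*Moreover, $\mathbb P_\lambda(o\leftrightarrow S_n)\to\theta(\lambda)$ uniformly on bounded sets of intensities. These conclusions do not need the continuity assumption of [FM].*

The uniform convergence follows from Dini's theorem: with bounded edges, the functions $\mathbb P_\lambda(o\leftrightarrow S_n)$ are continuous in $\lambda$ and decrease to $\theta(\lambda)$.

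Call a model in class (B) *heavy* if $\liminf_{u\to\infty}u^{1/12}\bar g(u)>0$. Theorem 1 is deduced from the next two results.

**Theorem 2.** *Assume (A) or (C), or assume (B) and that the model is not heavy. For all $\lambda,\varepsilon>0$ there are $\lambda'<\lambda$ and $\ell<\infty$ with the following property. With probability at least $\theta(\lambda)-\varepsilon$, the cluster of $o$ in $G^o_{\lambda'}$ is infinite even after deleting all edges longer than $\ell$ and all vertices outside $\mathbb R^2\times[-\ell,\ell]^{d-2}$.*

**Theorem 3.** *For a heavy model, there is $C$ such that $\mathbb P_{\lambda_c}(|C_o|\ge n)\le Cn^{-1/12}$ for all $n\geq 1$.*

No rate of decay at $\lambda_c$ is claimed for the other models.

### Method and conventions

The proof of Theorem 2 follows the scheme of [GM, KN, OA]: seeds, an extension estimate, and an exploration that maintains conditional connection probabilities. As in [Pei], entrances into a region are measured by their total intensity.

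The lattice extension estimate uses nested boxes, which long edges can jump over. Our main new step, Lemma 8, replaces them by a sparse random family of cubes, and needs no assumption on edge lengths. Lemmas 5–7 construct seeds for general marks and tails. Theorem 3 combines a bootstrap in the style of Hutchcroft [Hu] with Burton–Keane counting [BuK].

We use the Mecke formula, the Harris inequality, the monotone coupling in $\lambda$, and the mass-transport principle; see [LP, HHLM]. Balls $B(z,r)$ are closed, and $B_r=B(0,r)$. The subgraph induced by the vertices located in $U\subset\mathbb R^d$ is $G[U]$. For a finite vertex set $K$, let
$$\psi_K(x)=1-\prod_{y\in K}(1-\varphi(y,x)).$$

In all three classes, degrees are almost surely finite. Hence $S\leftrightarrow\infty$ in $G^S$ if and only if some $x\in S$ has a neighbour in an infinite cluster of $G$. Equivalently, $x\leftrightarrow\infty$ in $G^x$ for some $x\in S$.

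## 2. Gluing for Poisson graphs

In *hyperedge percolation*, finitely many subsets of a finite set are open independently, with arbitrary probabilities. Each open subset connects its elements. The Kozma–Nitzan inequality for this model [OA, Proposition 2.1] states that, for elements $s,t$ and a nonempty set $A$,
$$\mathbb P(s\leftrightarrow A,\ s\leftrightarrow t)\ge\mathbb P(s\leftrightarrow A)\min_{a\in A}\mathbb P(a\leftrightarrow t).\tag{1}$$
The appendix reproduces a proof.

A *finite system* consists of a finite set $V$ of fixed vertices and a Poisson process of finite total intensity on $X$. Given the points, edges are independent, with arbitrary symmetric measurable probabilities on $(V\sqcup X)^2$.

**Lemma 4.** *In a finite system, let $s\in V$ and $A\subset V$, and let $T\subset V\sqcup X$ be measurable. If $\mathbb P(a\not\leftrightarrow T)\le\delta$ for all $a\in A$, then $\mathbb P(s\leftrightarrow A,\ s\not\leftrightarrow T)\le\delta$.*

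*Proof.* By joining a new fixed vertex $t$ to every vertex in $T$, we may assume $T=\{t\}$. For $A\neq\emptyset$, we must show
$$\mathbb P(s\leftrightarrow A,\ s\not\leftrightarrow t)\le\max_{a\in A}\mathbb P(a\not\leftrightarrow t).\tag{2}$$

First consider site–bond percolation on a finite graph, with the sites of $V$ always open. This is hyperedge percolation on the set consisting of $V$ and all ordered pairs of distinct sites. The bond $uv$ is the hyperedge $\{(u,v),(v,u)\}$. The site $u$ is the hyperedge $\{(u,v):v\ne u\}$, with $u$ added if $u\in V$. So (1) gives (2) in this case.

Now let $\Lambda$ be the total Poisson intensity. Sample $n>\Lambda$ independent points from the normalised intensity, and keep each with probability $\Lambda/n$. Given the sample, this is a site–bond model.

For an event $E$ about connections among $V$, let $p_n(E)$ be its conditional probability given the sample. Poisson approximation gives $\mathbb Ep_n(E)\to\mathbb P(E)$. The variable $p_n(E)$ is an average over the set of kept indices, and terms with disjoint index sets are independent. Two independent index sets intersect with probability at most $\Lambda^2/n$, so $\operatorname{Var}p_n(E)\le\Lambda^2/n$. Thus $p_n(E)\to\mathbb P(E)$ in probability, and (2) passes to the limit. ∎

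## 3. Good marks and local connections

In Sections 3–6 we work under the hypotheses of Theorem 2 and fix $\lambda$ with $\theta(\lambda)>0$. If $\theta(\lambda)=0$ there is nothing to prove.

Let $\theta_a=\mathbb P((0,a)\leftrightarrow\infty)$ and $M_+=\{a:\theta_a>0\}$. By the Mecke formula, almost surely every vertex in an infinite cluster of $G$ has its mark in $M_+$. For $E\subset M$ put
$$\deg_\rho(a,E)=\int_E\int_{1/\rho\le|z|\le\rho}g(|z|,a,b)\,dz\,\nu(db).$$

**Lemma 5.** *For every $\varepsilon>0$ there is $M_0\subset M_+$ with $\nu(M_+\setminus M_0)<\varepsilon$ such that:*

* **(M1)** *There are $\rho,c_0>0$ with $\deg_\rho(a,M_0)\ge c_0$ for all $a\in M_0$.*
* **(M2)** *For every $\delta>0$ there are $k,r$ such that $\mathbb P(S\not\leftrightarrow\infty\text{ in }G^S)\le\delta$ whenever the finite set $S\subset\mathbb R^d\times M_0$ contains $k$ points at mutual distances greater than $2r$.*

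*Proof.* Let $e_r(a)$ be the $L^1$ distance between $\mathbf 1\{(0,a)\leftrightarrow\infty\}$ and its conditional expectation given $G^{(0,a)}[B_r]$. Martingale convergence gives $e_r(a)\to0$ as $r\to\infty$ through the integers. By Egorov's theorem, there are increasing sets $E_i\subset M_+$ with $\nu(M_+\setminus E_i)\to0$ such that, on $E_i$, we have $\theta_a\ge1/i$ and $e_r\to0$ uniformly.

For $k$ points with marks in $E_i$ and mutual distances greater than $2r$, the corresponding conditional expectations are independent. So the probability that none of the points is joined to infinity is at most
$$(1-1/i)^k+k\sup_{E_i}e_r .$$
Thus every subset of $E_i$ satisfies (M2).

A point with mark $a\in M_+$ has, with positive probability, a neighbour with mark in $M_+$. Hence $\lim_i\deg_i(a,E_i)>0$. Fix $i$ and $c_1>0$ such that
$$E=\{a\in E_i:\deg_i(a,E_i)\ge c_1\}$$
satisfies $\nu(M_+\setminus E)<\varepsilon/2$. Put $\rho=i$ and $c_0=c_1\varepsilon/4$, and define
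$$F_0=E_i,\qquad F_{j+1}=\{a\in F_j:\deg_\rho(a,F_j)\ge c_0\},\qquad M_0=\bigcap_jF_j.$$
Dominated convergence gives (M1).

For each pair in $F_0^2\setminus M_0^2$ there is $j$ such that both members lie in $F_j$ and at least one lies outside $F_{j+1}$. By symmetry of $g$,
$$c_1\nu(E\setminus M_0)\le\int_{F_0\setminus M_0}\deg_\rho(a,F_0)\,d\nu\le2\sum_j\int_{F_j\setminus F_{j+1}}\deg_\rho(a,F_j)\,d\nu\le2c_0 .$$
So $\nu(E\setminus M_0)\le\varepsilon/2$. ∎

A vertex set is **$k$-rich in $U$** if it contains $k$ Poisson points of $U\times M_0$ at mutual distances at least $1$. Added points, such as $o$, are not counted.

**Lemma 6.** *There are a set $M_0$ of positive measure satisfying (M1) and (M2), and a sequence $\mathcal N$ of scales tending to infinity, such that for every $k$,*
$$\mathbb P\big(o\leftrightarrow\infty,\ \text{the cluster of $o$ in $G^o[B_{20N}]$ is not $k$-rich in }B_{20N}\setminus B_N\big)\to0\quad\text{along }\mathcal N.\tag{M3}$$

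*Proof under (A).* Attach the ball $B(x,R(a_x))$ to each vertex $x$. Adjacent vertices have intersecting balls. Call a Poisson point, and its ball, *rare* if its mark lies in $M_+\setminus M_0$. We first use Gouéré's recursion [Go1] to show that rare balls do not connect far.

Let $\pi(r)$ be the probability that the rare balls of radius at most $r$ connect $B_r$ to $\partial B_{2r}$. This event depends only on centres in $B_{3r}$. Put
$$h(r)=\lambda\int_{M_+\setminus M_0}R^d\mathbf 1\{R>r\}\,d\nu.$$
A rare ball of radius greater than $r$ meets $B_{20r}$ with probability at most a constant times $h(r)$. Cover $\partial B_{10r}$ and $\partial B_{20r}$ by boundedly many balls of radius $r$ centred on these spheres. A crossing between the two spheres by balls of radius at most $r$ produces two independent translates of the event defining $\pi(r)$. Hence
$$\pi(10r)\le C\pi(r)^2+Ch(r),\qquad C=C(d).$$

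By Lemma 5 we can choose $M_0$ of positive measure with $h(0)\le1/(4C^2)$. Since $\pi(r)=0$ for $r<1$, induction gives $C\pi(r)\le1/2$ for all $r$. As $h(r)\to0$, it follows that $\pi(r)\to0$.

Fix $k$ and put $r=N/(20k)$. Since $B_{20N}$ is covered by $C(d,k)$ balls of radius $r$, the following hold with probability tending to one:

* $R(a_o)\le r$, and no Poisson ball of radius greater than $r$ meets $B_{21N}$;
* every component of the union of rare balls that meets $B_{4N}$ has diameter at most $4r$.

Suppose also that $o\leftrightarrow\infty$. Follow an infinite self-avoiding path from $o$ until it first leaves $B_{3N}$. Its edges have length at most $2r$, its Poisson vertices have marks in $M_+$, and each stretch of rare vertices has diameter at most $4r$. So it moves at most $8r$ between visits to marks in $M_0$. It therefore has a vertex with mark in $M_0$ in each shell
$$N+20ir<|x|\le N+20ir+10r,\qquad 0\le i<k.$$
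This proves (M3), along any sequence of scales.

*Proof under (B) and (C).* Take any $M_0$ of positive measure from Lemma 5. Let $K$ be the cluster of $o$ in $G^o[B_N]$, and put
$$W_N=\lambda\int_{|x|>N}\psi_K\,dm,\qquad W_N'=\lambda\int_{N<|x|\le20N}\psi_K\,dm.$$
Given $G^o[B_N]$, the neighbours of $K$ outside $B_N$ form a Poisson process of intensity $\lambda\psi_K\,dm$. Thus $\mathbb P(o\not\leftrightarrow\infty\mid G^o[B_N])\ge e^{-W_N}$. By Lévy's zero–one law, $W_N\to\infty$ almost surely on $\{o\leftrightarrow\infty\}$.

It suffices to show that $W'_N\to\infty$ in probability on this event, along some sequence. To see this, split the Poisson process in the annulus into two independent halves. The number of unit grid cubes containing a neighbour of $K$ from the first half is, given $G^o[B_N]$, a sum of independent indicators with mean at least $cW_N'$. So, with probability tending to one, there are arbitrarily many such neighbours at mutual distances at least $3$.

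Under (B) this gives (M3). Under (C), $g$ is bounded below for $r\le1$. Each of these neighbours then has, independently and with probability bounded below, a neighbour from the second half within distance $1$ and with mark in $M_0$. Again (M3) follows.

*The bound on $W_N'$ under (B).* If $\bar g$ eventually vanishes, then $W_N=W_N'$ for large $N$. Otherwise the positive sequence $2^{i/12}\bar g(2^i)$ has lower limit zero, because the model is not heavy. Its record minima give a sequence of scales $N$ with
$$\bar g(4N)\le N^{-1/12},\qquad \bar g(2N)-\bar g(4N)\ge\gamma\bar g(4N),\qquad\gamma=2^{1/12}-1.$$
Let $q(z)\le g(|z|)$ be the multiple of $g(|z|)\mathbf 1\{2N<|z|\le4N\}$ with integral $t=\gamma\bar g(4N)$. A union bound gives
$$W_N-W_N'\le\lambda|K|t/\gamma.$$

Let $F(x)=\sum_yq(x-y)$, summed over all vertices of $G^o[B_N]$, and let $F_K$ be the same sum over $K$. Both vanish unless $N<|x|\le5N$. Since $\psi_K\ge1-e^{-F_K}\ge F_K/(1+F)$, for every $j$ we have
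$$\lambda|K|t\le(1+j)W'_N+\lambda\int F\,\mathbf 1\{F>j\}\,dx.$$

Put $s=\log(1/t)$, which exceeds $1$ for large $N$. As $0\le q\le1$, the Poisson exponential formula gives
$$\mathbb Ee^{sF(x)}\le e^s\exp\big(\lambda t(e^s-1)\big)\le e^\lambda/t.$$
Also $F\mathbf 1\{F>j\}\le e^{sF}e^{-(s-1)j}$. With $j=12d+2$, the last integral therefore has expectation at most $CN^dt^{j-1}\le CN^{-1/12}$. So $W_N\le CW_N'+o(1)$ in probability, as required.

*The bound on $W_N'$ under (C).* Increase $\beta<1$ if necessary so that $\alpha\beta>1$. Put
$$F(t)=\sum_{y\in K}\kappa(a_y,t)^{-\alpha},\qquad I(r)=\int_0^1\min\{1,F(t)r^{-d\alpha}\}\,dt.$$
For $|z|\ge2N$ we have $\int_0^1\psi_K(z,t)\,dt\asymp I(|z|)$, with constants independent of $K$. In particular $W_N'\ge cN^dI(N)$. The function $F$ is nonincreasing, so if $F(1)\ge N^{d\alpha}$ then $W'_N\ge cN^d$.

Otherwise $F(1)N^{-d\alpha}\le I(N)$. For $r\ge N$ put $\sigma=(N/r)^{d/\beta}$. We have $F(ut)\le u^{-\alpha\beta}F(t)$ for $u\le1$. Splitting the integral at $\sigma$ gives
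$$I(r)\le\sigma I(N)+F(1)N^{-d\alpha}\sigma^{\alpha\beta}\int_\sigma^1t^{-\alpha\beta}\,dt\le C(N/r)^{d/\beta}I(N).$$
Since $\beta<1$, integration yields $W_N-W_N'\le CN^dI(N)\le CW'_N$. In both cases $W'_N\ge c\min\{N^d,W_N\}$, which tends to infinity on $\{o\leftrightarrow\infty\}$. ∎

From now on, $M_0,\rho,c_0$ and $\mathcal N$ are fixed.

## 4. Seeds

Tile $\mathbb R^d$ by half-open cubes of side $L$, and let $Q(x)$ be the cube containing $x$. A **seed kernel** assigns to each $x_0\in\mathbb R^d\times M_0$ a probability law on $(Q(x_0)\times M_0)^n$ of the form
$$\sigma_{x_0}(dx_1\cdots dx_n)=f(x_0,\dots,x_n)\prod_{i=1}^n\varphi(x_{p(i)},x_i)\,\lambda m(dx_i).\tag{3}$$
Here $L$, $n$ and the parent map $p(i)<i$ are fixed, and $f\ge0$ is bounded and measurable. We take $f=0$ unless all the points lie in $Q(x_0)\times M_0$. The *seed* is $S=\{x_0,\dots,x_n\}$, and its *tree edges* are the pairs $x_{p(i)}x_i$.

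**Lemma 7.** *For every $\delta>0$ there is a seed kernel with the following property. For every $k$, all sufficiently large $N\in\mathcal N$, all $x\in\mathbb R^d\times M_0$, and all $y\in\mathbb R^d$ with $|x-y|\le30.15N$,*
$$\int\sigma_x(dS)\,\mathbb P\big(\text{the cluster of $S$ in $G^S[B(x,22N)]$ is not $k$-rich in }B(y,30N)\big)\le\delta.$$

It is essential that the kernel does not depend on $k$.

*Proof.* Choose unit vectors $e_1,\dots,e_J$ such that the sets $\{w:w\cdot e_i\ge1/2\}$ cover the unit sphere. Choose $\delta_1>0$ and $n_2$ with
$$(2\delta_1)^{1/J}+(1-1/(2J))^{n_2}\le\delta.$$

*Construction.* Given a unit vector $u$, a *$u$-step* from $v\in\mathbb R^d\times M_0$ chooses $v'$ with law proportional to $\varphi(v,v')m(dv')$, restricted to
$$a_{v'}\in M_0,\qquad 1/\rho\le|v'-v|\le\rho,\qquad\Big|\frac{v'-v}{|v'-v|}-u\Big|\le\frac1{2\sqrt d}.$$
By (M1) and rotation invariance, the normalising constant is bounded below. In particular, the new mark has a uniformly bounded density with respect to $\nu$.

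An *arm* from $v$ is the set of new points obtained by choosing $u$ uniformly and making $n_1$ successive $u$-steps. Its law is invariant under rotations about $v$. Each step advances by at least $1/(2\rho)$ in direction $u$. By (M2), we can choose $n_1$ so that every arm $S'$ satisfies $\mathbb P(S'\not\leftrightarrow\infty)\le\delta_1$.

Choose $n_0>2\sqrt d\,\rho^2n_1$ and $L>2(n_0+n_1)\rho$. Starting at $x$, make $n_0$ successive $u$-steps, where $u\in\{\pm d^{-1/2}\}^d$ points in each coordinate towards the farther face of $Q(x)$. Call the endpoint $z$. Attach $n_2$ independent arms at $z$. The choices of $n_0$ and $L$ keep all points in $Q(x)$, and the resulting law has the form (3).

*Reaching an annulus.* Condition on $z$ and its mark. Let $h_N(a)$ be the probability in (M3) for root mark $a$ and richness $Jk$. Then $\int h_N\,d\nu\to0$ along $\mathcal N$.

For an arm $S'$, let $K(S')$ be its cluster in $G^{S'}[B(z,21N)]$. If $S'\leftrightarrow\infty$, then $v\leftrightarrow\infty$ in $G^v$ for some $v\in S'$. So, once $N\ge2n_1\rho$,
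$$\mathbb P\big(K(S')\text{ is not $Jk$-rich in }\{N/2\le|\cdot-z|\le21N\}\big)\le\delta_1+\sum_{v\in S'}h_N(a_v).$$
The marks in the arm have bounded densities. Hence for large $N\in\mathcal N$, uniformly in $z$, the right side is at most $2\delta_1$ for a set of arms of probability at least $1/2$.

*Choosing a direction.* For a unit vector $e$, put
$$V(e)=\{w:N/2\le|w-z|\le21N,\ (w-z)\cdot e\ge|w-z|/2\}.$$
Call $S'$ *good for $e$* if $K(S')$ fails to be $k$-rich in $V(e)$ with probability at most $(2\delta_1)^{1/J}$.

A set that is $Jk$-rich in the annulus is $k$-rich in some $V(e_i)$. By the Harris inequality, each of the arms just described is therefore good for some $e_i$. By rotation invariance, an arm is good for any prescribed $e$ with probability at least $1/(2J)$. So, except with averaged probability $\delta$, the cluster of one of the $n_2$ arms is $k$-rich in $V(e)$.

Take $e$ pointing from $z$ to $y$, or arbitrary if $z=y$. For large $N$ we have $B(z,21N)\subset B(x,22N)$ and $s:=|z-y|/N\le30.2$. If $w\in V(e)$ and $t=|w-z|/N$, then
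$$|w-y|^2\le(s^2-st+t^2)N^2.$$
The convex function $s^2-st+t^2$ is below $900$ at the four corners of $[0,30.2]\times[1/2,21]$. Hence $V(e)\subset B(y,30N)$. ∎

## 5. Moving a cluster through a fresh region

An *environment* is a fixed finite graph with a distinguished vertex $o$, together with an arbitrary measurable function $\varphi(v,\cdot):X\to[0,1]$ for each of its vertices $v$.

Given a bounded Borel set $D\subset\mathbb R^d$, form a graph $\Gamma$ from the environment and $G[D]$ by joining each environment vertex $v$ to each Poisson point $x$ independently with probability $\varphi(v,x)$. In this section, $C_o$ is the cluster of $o$ in $\Gamma$.

**Lemma 8.** *Given a seed kernel and $\delta\in(0,1)$, there is $k$ such that the following holds for every $D$ and every environment. Let $U\subset D$ be a union of cubes of the tiling. Let $T\subset X$ be a random measurable set, independent of $\Gamma$ and taking finitely many values. Suppose that*
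$$\int\sigma_x(dS)\,\mathbb P(S\not\leftrightarrow T\text{ in }G^S[D])\le\delta^2\qquad\text{for all }x\in U\times M_0.\tag{4}$$
*Then $\mathbb P(C_o\text{ is $k$-rich in }U,\ o\not\leftrightarrow T)\le7\delta$.*

*Proof.* Let $\Pi$ be a Poisson variable of mean $\lambda L^d$, and set
$$C_*=(1+\|f\|_\infty)\,\mathbb E(n+1+\Pi)^{n+1},\qquad b=4C_*/\delta,\qquad J=\lceil2be^b/\delta^2\rceil.$$

*Step 1: a random region with many entrances.* Give the cubes $Q\subset U$ independent uniform labels $t_Q\in[0,1]$, independent of $(\Gamma,T)$. For $j\ge1$ put
$$Z_j=\bigcup_{t_Q\le2^{-j}}Q\times M_0,\qquad w_j(K)=\lambda\int_{Z_j}\psi_K\,dm.$$
Let $K_j$ be the cluster of $o$ after deleting the Poisson points in $Z_j$, and let $W_j=w_j(K_j)$. A *contact* is a Poisson point of $Z_j$ adjacent to $K_j$.

Given the labels and the graph outside $Z_j$, the number of contacts is Poisson with mean $W_j$. If there is no contact, then $C_o=K_j$. Therefore
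$$\mathbb P(\delta\le W_j\le b)\le e^b\,\mathbb P(\delta\le w_j(C_o)\le b).\tag{5}$$

The cluster $C_o$ is independent of the labels. Given $C_o$, the sequence $2^jw_j(C_o)$ is thus a martingale in the filtration generated by $(Z_j)$. Let $\tau$ be the first $j$ with $w_j(C_o)\le b$. By Markov's inequality,
$$\mathbb P(w_{\tau+i}(C_o)\ge\delta)\le2^{-i}b/\delta\qquad(i\ge0).$$
So the expected number of $j$ with $\delta\le w_j(C_o)\le b$ is at most $2b/\delta$. By (5), some deterministic $j\le J$ satisfies $\mathbb P(\delta\le W_j\le b)\le\delta$. Fix this $j$, and write $Z,K,W$ for $Z_j,K_j,W_j$.

The cluster $C_o$ meets $Z$ only if there is a contact, so $\mathbb P(W<\delta,\ C_o\cap Z\ne\emptyset)\le\delta$.

If $C_o$ is $k$-rich in $U$, it meets $Q\times M_0$ for at least $k/C(L,d)$ cubes $Q\subset U$. Given $C_o$, it then misses $Z$ with probability at most $(1-2^{-J})^{k/C(L,d)}$. Choose $k$ to make this at most $\delta$. This choice does not depend on $D$, $U$, $T$ or the environment. We obtain
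$$\mathbb P(C_o\text{ is $k$-rich in }U,\ W\le b)\le3\delta.\tag{6}$$

*Step 2: gluing.* Let $\mathcal I$ be generated by the labels, by $T$, and by the graph induced on the Poisson points in $Z$. Let $A$ be the set of those Poisson points $x\in Z$ with $\mathbb P(x\not\leftrightarrow T\mid\mathcal I)\le\delta$.

Given $\mathcal I$, the graph $\Gamma$ is a finite system. Its fixed vertices are the environment and the points in $Z$. Lemma 4 gives
$$\mathbb P(o\leftrightarrow A,\ o\not\leftrightarrow T)\le\delta.\tag{7}$$

*Step 3: some contact lies in $A$.* Let $\mathcal O$ be generated by the labels and the graph outside $Z$. Summing over ordered tuples of distinct Poisson points in $Z$, put
$$Y=\sum f(x_0,\dots,x_n)\,\mathbf 1\{x_0\text{ is a contact, and all tree edges are present}\}.$$
Let $Y'$ be the part of this sum with $x_0\notin A$.

By (3) and the Mecke formula, $\mathbb E[Y\mid\mathcal O]=W$. In $\mathbb E[Y^2\mid\mathcal O]$, pairs of disjoint tuples contribute exactly $W^2$. Two overlapping tuples lie in the same cube. Bound the weight of the second tuple by $\|f\|_\infty$ and apply the Mecke formula to the first. This gives
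$$\operatorname{Var}(Y\mid\mathcal O)\le C_*W.$$

Given the labels, $\mathcal I$ and $\mathcal O$ are independent. Given both, a point $x\in Z$ is a contact with probability $\psi_K(x)$. So the Mecke formula also gives
$$\mathbb E[Y'\mid\mathcal O]=\lambda\int_Z\psi_K(x)\int\sigma_x(dS)\,\mathbb P^S(x\notin A)\,m(dx).$$
Here $\mathbb P^S$ is the law, given only the labels, in which $S$ is added and its tree edges are forced to be present.

Under $\mathbb P^S$, the conditional law of the rest of the graph given $\mathcal I$ is given by the same kernel as before. Moreover $S$ is connected, and $\Gamma$ contains $G[D]$. By Markov's inequality,
$$\mathbb P^S(x\notin A)\le\delta^{-1}\mathbb P^S(x\not\leftrightarrow T)\le\delta^{-1}\mathbb P(S\not\leftrightarrow T\text{ in }G^S[D]).$$
Hence (4) gives $\mathbb E[Y'\mid\mathcal O]\le\delta W$.

If $Y>Y'$, then $o\leftrightarrow A$. On $\{W>b\}$ we therefore have
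$$\mathbb P(o\not\leftrightarrow A\mid\mathcal O)\le\mathbb P(Y\le W/2\mid\mathcal O)+\mathbb P(Y'\ge W/2\mid\mathcal O)\le\frac{4C_*}b+2\delta=3\delta.$$
Combining this with (6) and (7) proves the lemma. ∎

**Lemma 9.** *For every $\eta\in(0,1)$ there is $k$ such that the following holds for all large $N\in\mathcal N$ and then all $\lambda'\le\lambda$ sufficiently close to $\lambda$. Let $|y-y'|=500N$, and let $D$ be the $60N$-neighbourhood of the segment $[y,y']$. For every environment, at intensity $\lambda'$,*
$$\mathbb P\big(C_o\text{ is $k$-rich in }B(y,30N)\text{ but not in }B(y',30N)\big)\le\eta.$$

*Proof.* First work at intensity $\lambda$. Put $\delta=10^{-5}\eta$. Take the seed kernel of Lemma 7 with error $\delta^2/2$, and then take $k$ from Lemma 8.

Tile space by *cells* of side $1/d$. A set that is $k'$-rich meets at least $k'$ cells. Conversely, there is $c_d$ such that points in $c_dk$ different cells include $k$ points at mutual distances at least $1$. Put $h=\delta/(c_dk)$, and choose $k'$ with $(1-h)^{k'}\le\delta^2/2$.

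Divide $[y,y']$ into $5000$ steps $[y_i,y_{i+1}]$ of length $N/10$, and consider one step. Let $U$ be the union of the $L$-cubes meeting $B(y_i,30N)$. Select each cell independently with probability $h$. Let $T$ consist of the points of $B(y_{i+1},30N)\times M_0$ located in selected cells.

For large $N$, every $x\in U$ satisfies $|x-y_{i+1}|\le30.15N$ and $B(x,22N)\subset D$. Lemma 7, applied with richness $k'$, then gives (4). By Lemma 8,
$$\mathbb P(C_o\text{ is $k$-rich in }B(y_i,30N),\ o\not\leftrightarrow T)\le7\delta.$$
Since $T$ is independent of $C_o$,
$$\mathbb P(o\leftrightarrow T,\ C_o\text{ is not $k$-rich in }B(y_{i+1},30N))\le hc_dk=\delta.$$

Summing over the steps gives a total error of $40000\,\delta<\eta/2$. Finally, the graphs at intensities $\lambda$ and $\lambda'$ can be coupled to agree except with probability $(\lambda-\lambda')\mathrm{Leb}(D)$, uniformly in the environment. ∎

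## 6. Proof of Theorem 2

Choose $\eta$ so small that
$$4\sqrt\eta+\sum_{n\ge4}n(40\sqrt\eta)^n\le\varepsilon/2.$$
Take $k$, $N$ and $\lambda'<\lambda$ as in Lemma 9. By (M3), for $N$ large and then $\lambda'$ close to $\lambda$, we also have
$$\mathbb P\big(\text{the cluster of $o$ in $G^o_{\lambda'}[B_{20N}]$ is $k$-rich in }B_{20N}\big)\ge\theta(\lambda)-\varepsilon/2.\tag{8}$$
We work in $G^o_{\lambda'}$ with all edges longer than $\ell=1000N$ deleted.

For $v\in\mathbb Z^2$ let $y_v=(500Nv,0)\in\mathbb R^d$ and $\Lambda_v=B(y_v,200N)$. For neighbours $v,w$, let $D_{vw}$ be the $60N$-neighbourhood of $[y_v,y_w]$, and put $H_{vw}=D_{vw}\setminus(\Lambda_v\cup\Lambda_w)$. The balls $\Lambda_v$ and the corridors $H_{vw}$ are pairwise disjoint and lie in the slab. No edge inside a tube $D_{vw}$ has been deleted.

Let $E_w(U)$ be the event that the cluster of $o$ in the subgraph on $U$ is $k$-rich in $B(y_w,30N)$.

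**The exploration.** To *reveal* a region means to reveal its Poisson points, the edges among them, and their edges to $o$ and to previously revealed points. First examine the site $0$ by revealing $o$ and $\Lambda_0$. Then, as long as some good site $v$ has an unexamined neighbour $w$, choose such a pair by a fixed rule and examine $w$ by revealing $H_{vw}\cup\Lambda_w$.

Let $U_w$ be the whole revealed region, and $\mathcal F_w$ the available information, just after $w$ is examined. Declare $w$ *good* if $E_w(U_w)$ holds and, for every unexamined neighbour $w'$,
$$\mathbb P\big(E_{w'}(U_w\cup H_{ww'}\cup\Lambda_{w'})\mid\mathcal F_w\big)\ge1-\sqrt\eta.\tag{9}$$
Otherwise declare $w$ *bad*.

**Each site is likely to be good.** Condition on the history just before $w\ne0$ is examined from $v$.

The event $E_w(U_v\cup H_{vw}\cup\Lambda_w)$ had conditional probability at least $1-\sqrt\eta$ when $v$ was declared good. Since then, no point of $H_{vw}\cup\Lambda_w$ and no edge incident to such a point has been revealed. So this conditional probability is unchanged, and $E_w(U_w)$ fails with probability at most $\sqrt\eta$.

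Let $w'$ be an unexamined neighbour of $w$, and put $U'=U_w\cup H_{ww'}\cup\Lambda_{w'}$. The tube $D_{ww'}$ is still entirely unrevealed. Condition further on $o$ and the graph on $U'\setminus D_{ww'}$, and regard these as an environment. Lemma 9 shows that $E_w(U')\setminus E_{w'}(U')$ has probability at most $\eta$. The same bound holds after averaging over the additional conditioning.

The event $E_w(U_w)$ is $\mathcal F_w$-measurable and is contained in $E_w(U')$. By Markov's inequality, the probability that it holds while (9) fails for $w'$ is at most $\sqrt\eta$.

Thus every examined site $w\ne0$ is bad with conditional probability at most $5\sqrt\eta$. The same argument, together with (8), shows that $0$ is good with probability at least $\theta(\lambda)-\varepsilon/2-4\sqrt\eta$.

**Conclusion.** By successive conditioning, any $n$ prescribed nonzero sites are all examined and bad with probability at most $(5\sqrt\eta)^n$. If $0$ is good and the exploration stops, then $0$ is surrounded by a circuit of bad sites, with diagonal steps allowed. There are at most $n8^n$ such circuits of length $n$.

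So there are infinitely many good sites with probability at least $\theta(\lambda)-\varepsilon$. For each good site $w$, the cluster of $o$ in the truncated slab graph has a vertex in $\Lambda_w$. That cluster is then infinite. ∎

## 7. Proof of Theorem 3

We use two known facts about class (B). First, $0<\lambda_c<\infty$ [MR, Theorem 6.1]. Second, $\mathbb E_\lambda|C_o|<\infty$ for $\lambda<\lambda_c$; see [Me] and, for general integrable connection functions, [Hi, CL1].

Fix $\lambda\in[\lambda_c/2,\lambda_c)$. The constants below do not depend on $\lambda$. Put $P_j=\mathbb P_\lambda(|C_o|\ge j)$. Since the mean cluster size is finite, the maximum
$$\Theta=\max_j j^{1/12}P_j$$
is attained at some $j=n$. We bound $\Theta$.

Call a vertex a *trifurcation* if deleting it splits its cluster into components of which at least three have at least $n$ vertices.

**Upper bound.** A finite connected graph with $s$ vertices has at most $s/n$ trifurcations. Indeed, take a depth-first search tree. After deleting $v$, each component not containing the root is the subtree of a child of $v$. So a trifurcation has two children whose subtrees have size at least $n$.

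The vertices whose subtrees have size at least $n$ form a rooted tree. Its leaves have disjoint subtrees, so there are at most $s/n$ leaves, and hence at most $s/n$ vertices with two or more children. This proves the claim.

Let each trifurcation spread unit mass evenly over its cluster. Mass transport gives
$$\mathbb P(o\text{ is a trifurcation})\le1/n.\tag{10}$$

**Lower bound.** Since the model is heavy, $\bar g(n^2)\ge cn^{-1/6}$. Choose a multiple $q(z)\le g(|z|)$ of $g(|z|)\mathbf 1\{|z|>n^2\}$ with
$$\mu:=\lambda\int q=c_1n^{-1/6}\le1,$$
where $c_1>0$ is a constant. Declare each edge $ox$ *special* independently with probability $q(x)/g(|x|)$. The number $\Pi$ of special neighbours of $o$ is Poisson with mean $\mu$.

Let $Y$ count the ordered triples of special neighbours that lie in three different clusters of $G$, each of size at least $n$. If $Y>0$, then $o$ is a trifurcation.

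Put $\tau(z)=\mathbb P(0\leftrightarrow z\text{ in }G^{\{0,z\}})$, and let $x_1,x_2,x_3$ be independent with density proportional to $q$. By the Harris inequality, their clusters in $G^{\{x_1,x_2,x_3\}}$ all have size at least $n$ with probability at least $P_n^3$. If these clusters are not distinct, then some pair of the points is connected without using the third. The Mecke formula therefore gives
$$\mathbb EY\ge\mu^3\big(P_n^3-3\,\mathbb E\tau(x_1-x_2)\big).\tag{11}$$

The cluster of $0$ in $G^{\{0,z\}}$ is contained in the union of the cluster of $0$ in $G^0$ and that of $z$ in $G^z$. Hence $\tau\le2P_{n^3}+\tau_1$, where $\tau_1(z)$ is the probability that $0$ and $z$ lie in a common cluster of size at most $2n^3$.

By the Mecke formula, $\lambda\int\tau_1\le2n^3$. Write $\tau_1(z)=f(|z|^2)$. Since $f\le1$ and $d\ge2$, we get $\int_0^\infty f\le Cn^3$.

Given $|x_1|$ and $|x_2|$, which exceed $n^2$, we have
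$$|x_1-x_2|^2=|x_1|^2+|x_2|^2-2|x_1||x_2|U,$$
where $U$ has density at most $C(1-u^2)^{-1/2}$ on $(-1,1)$. The event $|U|>1-1/n$ has probability at most $Cn^{-1/2}$. Elsewhere the density is at most $Cn^{1/2}$. Thus
$$\mathbb E\tau_1(x_1-x_2)\le Cn^{-1/2}+Cn^{1/2}\,n^3/n^4\le Cn^{-1/2}.$$

It follows that $3\,\mathbb E\tau(x_1-x_2)\le(6\Theta+C)n^{-1/4}$, whereas $P_n^3=\Theta^3n^{-1/4}$. So either $\Theta^3\le2(6\Theta+C)$, which bounds $\Theta$, or (11) gives $\mathbb EY\ge\mu^3P_n^3/2$.

In the second case, $Y\le\Pi(\Pi-1)(\Pi-2)$ and $\mu\le1$ give $\mathbb EY^2\le C\mu^3$. By Cauchy–Schwarz,
$$\mathbb P(Y>0)\ge c\mu^3P_n^6\ge c'\,\Theta^6/n.$$
Now (10) bounds $\Theta$ in this case too.

We have shown that $\mathbb P_\lambda(|C_o|\ge j)\le Cj^{-1/12}$ for all $j$, uniformly in $\lambda\in[\lambda_c/2,\lambda_c)$. The event $\{|C_o|\ge j\}$ has a finite witness, so its probability is left-continuous in $\lambda$ by the monotone coupling. Let $\lambda\uparrow\lambda_c$. ∎

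## 8. Proof of Theorem 1

Use the monotone coupling. If $C_o$ is finite at intensity $\lambda$, then $\int\psi_{C_o}\,dm<\infty$. Almost surely, $C_o$ is then unchanged by a sufficiently small increase of the intensity. So $\theta$ is right-continuous.

Theorem 2 gives left-continuity for every model that is not heavy. For a heavy model, Theorem 3 gives $\theta=0$ on $[0,\lambda_c]$. For $\lambda>\lambda_c$ we use the argument of van den Berg and Keane [BeK].

In class (B) the infinite cluster is almost surely unique [MR, CL2]. Fix $\lambda_0\in(\lambda_c,\lambda)$. By ergodicity, $G_{\lambda_0}$ has an infinite cluster, and this lies in the infinite cluster of $G_\lambda$. If $o\leftrightarrow\infty$ at intensity $\lambda$, then a finite path joins $o$ to the infinite cluster of $G_{\lambda_0}$. Almost surely this path is already present at some intensity below $\lambda$. So $\theta$ is left-continuous at $\lambda$.

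Finally, $\theta(0)=0$ and $\theta=0$ on $[0,\lambda_c)$, so $\theta(\lambda_c)=0$. ∎

## Appendix: the inequality (1)

This proof is not new. It is Jorritsma's version [Jo] of the proofs in [Le, OA], written for hyperedges.

By continuity, assume all probabilities lie in $(0,1)$. Clusters are vertex sets, and $\omega\setminus U$ is the configuration $\omega$ with all hyperedges meeting $U$ closed. We repeatedly use the fact that the event "the cluster of a given set equals $U$" depends only on the hyperedges meeting $U$.

Write $A=\{a_1,\dots,a_n\}$. Let $C_r$ be the cluster of $a_r$, let $C(s)$ be that of $s$, and put $B_r=C_1\cup\dots\cup C_{r-1}$. Define
$$W_r=\mathbf 1\{a_r\notin B_r\}\Big(\mathbf 1\{s\in C_r\}-\sum_{j\ge r}\gamma_j\mathbf 1\{a_j\in C_r\}\Big).$$
This is a function of $C_r$. Choose $\gamma_n,\dots,\gamma_1$ successively so that $\mathbb EW_r=0$ for all $r$. For every set function $F$,
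$$\sum_rF(C_r)W_r=F(C(s))\mathbf 1\{s\leftrightarrow A\}-\sum_j\gamma_jF(C_j).\tag{12}$$
Taking $F=1$ gives $\sum_j\gamma_j=\mathbb P(s\leftrightarrow A)$.

We show by downward induction on $r$ that $\mathbb E[F(C_r)W_r]\ge0$ for every increasing $F$. Put
$$f(U)=\mathbb EF(C_r(\omega\setminus U)),\qquad (PF)(U)=\mathbb Ef(B_r(\omega\setminus U)),$$
$$\Delta=\mathbf 1\{a_r\notin B_r\}\big(F(C_r)-f(B_r)\big),\qquad\Phi(U)=-\mathbb E\Delta(\omega\setminus U).$$
With $B=B_r(\omega\setminus U)$, we have
$$\Phi(U)=\mathbb E\Big[\mathbf 1\{a_r\notin B\}\big(F(C_r(\omega\setminus B))-F(C_r(\omega\setminus U))\big)\Big].$$
If $a_r\notin B$, then $C_r(\omega\setminus U)$ avoids $B$, so it is contained in $C_r(\omega\setminus B)$. Also, $B$ decreases as $U$ increases. Hence $\Phi$ is nonnegative and increasing.

Given $B_r$ and the states of the hyperedges meeting it, $\Delta$ has mean zero and $W_1,\dots,W_{r-1}$ are determined. Use (12) with $F=1$, and then condition on $C_j$ and on $C(s)$ respectively:
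$$\mathbb E[\Delta W_r]=-\sum_{j>r}\mathbb E[\Delta W_j]-\mathbb E[\Delta;\,s\not\leftrightarrow A]=\sum_{j>r}\mathbb E[\Phi(C_j)W_j]+\mathbb E[\Phi(C(s));\,s\not\leftrightarrow A]\ge0.$$
Conditioning on $C_r$ gives $\mathbb E[f(B_r)W_r]=\mathbb E[PF(C_r)W_r]$. Therefore
$$\mathbb E[F(C_r)W_r]\ge\mathbb E[PF(C_r)W_r].$$

The Markov operator $P$ preserves increasing functions, and from every state it moves to $\{a_r\}$ with probability bounded below. So $P^iF$ converges to a constant. Since $\mathbb EW_r=0$, iteration completes the induction.

Taking $F(C)=-\mathbf 1\{C\cap A\subset\{a_r\}\}$ now shows that $\gamma_r\ge0$. Taking $F(C)=\mathbf 1\{t\in C\}$ in (12) gives
$$\mathbb P(s\leftrightarrow A,\ s\leftrightarrow t)\ge\sum_j\gamma_j\,\mathbb P(a_j\leftrightarrow t),$$
which implies (1). ∎
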